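\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{ques}[prop]{Question}
\theoremstyle{definition}
\newtheorem{definition}[prop]{Definition}
\newtheorem{ex}[prop]{Example}
\newtheorem{rmk}[prop]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\saw}[1]{\left(\!\!\left(#1\right)\!\!\right)}
\newcommand{\sgn}{\operatorname{sgn}}

\begin{document}

\title{The Casson--Gordon problem for two-bridge knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 1975, Casson and Gordon showed that certain signature invariants of a two-bridge ribbon knot are all equal to $\pm1$. They found three families of ribbon knots, and raised the problem of whether any other two-bridge knot passes their test. We prove that none does. It follows that a two-bridge knot is ribbon if it is topologically homotopy-ribbon, or if it is topologically slice and its determinant is a prime power. We also list the lens spaces that bound a topological rational homology ball whose fundamental group is carried by the boundary. The argument loosely resembles the changemaker approach to Dehn surgery realization problems.
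\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Two-bridge knots are the usual first test for a new idea in knot concordance, because their double branched covers are lens spaces. If a knot bounds a disk in $B^4$, then its double branched cover bounds a rational homology ball. This leads to the following realization problem, which makes sense in both the smooth and the topological category.

\begin{ques}\label{ques:slice}
Which two-bridge knots are slice, and which lens spaces bound rational homology balls?
\end{ques}

Write $K(p,q)$ for the two-bridge knot or link whose double branched cover is $L(p,q)$. It is a knot when $p$ is odd. If $L(p,q)$ bounds a rational homology ball, then $p=m^2$ for an integer $m$. Casson and Gordon \cite{CG} found a much finer obstruction. For $0<q<m^2$ and $0<r<m$, let $\Delta_r$ be the triangle with vertices $(0,0)$, $(mr,0)$ and $(mr,qr/m)$. Count its integer points with weight $1$ in the interior, $\frac12$ on the open edges, $\frac14$ at $(mr,0)$ and $0$ at the origin, and call the total $\operatorname{int}\Delta_r$. Then
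\begin{equation}\label{eq:sigma}
\sigma(m,q,r)=4\,(\operatorname{area}\Delta_r-\operatorname{int}\Delta_r)
\end{equation}
is an odd integer, and it is a twisted signature invariant of $L(m^2,q)$. They proved that it equals $\pm1$ for every $r$ if $K(m^2,q)$ is a ribbon knot. They also exhibited ribbon knots, namely those of Table~\ref{table:Types} with $m$ odd, and their calculations turned up no other solution. What remained was a question about integer points in triangles.

\begin{ques}[Casson--Gordon]\label{ques:CG}
Suppose that $\sigma(m,q,r)=\pm1$ for all $0<r<m$. Must $K(m^2,q)$ belong to one of the three known families?
\end{ques}

Lisca \cite{Lisca} answered the smooth version of Question~\ref{ques:slice} by a different route, using Donaldson's theorem \cite{Donaldson} and a classification of lattice embeddings. Baker, Buck and Lecuona \cite{BBL} pointed out a subfamily with $m$ even that is missing from his statement, and realized all the lens spaces in the list by surgeries on knots in $S^1\times S^2$. These results say nothing about locally flat disks, and they do not decide Question~\ref{ques:CG}. Eisermann and Lamm \cite{EL} posed it again as an open problem after Lisca's work, and supported a positive answer by computer calculations. In the topological category, Feller and McCoy \cite{FM} showed that the smooth and topological slice genera of a two-bridge knot can differ. Miller \cite{Miller} used twisted Alexander polynomials to obstruct the sliceness of certain two-bridge knots on which the Casson--Gordon signatures of prime power order give no information.

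Our main result answers Question~\ref{ques:CG}, for even as well as odd $m$.

\begin{theorem}\label{thm:Classification}
Let $m>1$ and $q$ be relatively prime, and let $qq^*\equiv1\pmod{m^2}$. Then $\sigma(m,q,r)=\pm1$ for all $0<r<m$ if and only if one of $\pm q,\pm q^*$ is congruent modulo $m^2$ to an entry of Table~\ref{table:Types}.
\end{theorem}

\begin{table}[ht]\centering
\caption{The solutions $q$, up to sign and inversion modulo $m^2$}\label{table:Types}
\begin{tabular}{@{}lll@{}}\toprule
Type & $q$ & Range of parameters\\ \midrule
{\bf 1} & $km\pm1$ & $\gcd(k,m)\le2$\\
{\bf 2} & $d(m\pm1)$ & $d>1$ divides $2m\mp1$\\
{\bf 3} & $d(m\pm1)$ & $d>1$ is odd and divides $m\pm1$\\ \bottomrule
\end{tabular}
\end{table}

Signatures are insensitive to smooth structures, so Theorem~\ref{thm:Classification} has consequences for the topological version of Question~\ref{ques:slice}. Recall that a knot $K$ is {\it topologically homotopy-ribbon} if it bounds a locally flat disk $D\subset B^4$ such that $\pi_1(S^3\setminus K)\to\pi_1(B^4\setminus D)$ is onto.

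\begin{theorem}\label{thm:Top}
\leavevmode
\begin{enumerate}
\item A lens space $Y$ bounds a topological rational homology ball $W$ with $\pi_1(Y)\to\pi_1(W)$ onto if and only if it bounds a smooth rational homology ball.
\item A two-bridge knot is topologically homotopy-ribbon if and only if it is ribbon.
\item A two-bridge knot whose determinant is a prime power is topologically slice if and only if it is ribbon.
\end{enumerate}
\end{theorem}

\begin{rmk}
We do not prove that every topologically slice two-bridge knot is ribbon. For a general slice disk, the Casson--Gordon obstruction applies only to characters of prime power order, whereas the hypothesis of Theorem~\ref{thm:Classification} involves all $r$.
\end{rmk}

Our proof loosely resembles the solution of the prism manifold realization problem for $q<0$ by Ballinger, Hsu, Mackey, Ni, Ochse and Vafaee \cite{BHMNOV}, which builds on Greene's work on lens spaces \cite{Greene}. Their argument has two stages. First, the correction terms of Ozsv\'ath and Szab\'o \cite{OSz} force a certain set of integers to have no gaps; this is the changemaker condition. Second, the relevant lattice is described in two ways, and the two descriptions are compatible only for a short list of parameters.

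Donaldson's theorem, on which their first stage rests, is not available to us, and our first stage is a direct argument. We attach to $L(m^2,q)$ a set of $m$ integers, the {\it deviations}, which record differences of correction terms. A smooth rational homology ball would force the deviations to have no gaps (Remark~\ref{rmk:Correction}). We show that the Casson--Gordon condition, together with the conjugation symmetry of the correction terms, forces a weaker bound which is still strong enough, and that it also prescribes the sign of each deviation. In the second stage, we list the points of a planar lattice in a certain rectangle in two ways, from bottom to top and from left to right. The signs are periodic in the first order, and the three gap theorem governs the second. Comparing them produces Table~\ref{table:Types}.

That correction terms and Casson--Gordon invariants of lens spaces are both expressed by Dedekind--Rademacher sums was observed by Jabuka, Robins and Wang \cite{JRW}. The counting function behind the deviations also computes the genus of a simple knot in a lens space; see Rasmussen \cite{Rasmussen}, and see Greene, Liang and Luecke \cite{GLL} for the classification of simple knots of genus zero. None of these results is needed below. The proof of the ``only if'' part of Theorem~\ref{thm:Classification} is elementary, and it is independent of \cite{Lisca}.

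\subsection{Organization}
Section~\ref{sec:Background} reviews the Casson--Gordon obstruction and converts it into information about the deviations. In Section~\ref{sec:Rectangle} we bound the deviations and study the two orderings of the lattice points in a rectangle. At most three different steps occur between horizontally consecutive points. Section~\ref{sec:Three} rules out the case of three steps, and Section~\ref{sec:q} determines $q$ in the remaining case. The main results are proved in Section~\ref{sec:Proofs}.

\section{Background}\label{sec:Background}

Throughout, $m>1$, $n=m^2$, and $q$ is relatively prime to $m$. We write $[x]_N$ for the least nonnegative residue of $x$ modulo $N$. Let $\saw{x}=x-\lfloor x\rfloor-\frac12$ if $x\notin\Z$, and $\saw{x}=0$ if $x\in\Z$. A prime on a sum means that its first and last terms have weight $\frac12$.

\subsection{Casson--Gordon invariants of lens spaces}
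Counting the points of $\Delta_r$ column by column turns \eqref{eq:sigma} into the first equality in
\begin{equation}\label{eq:Sum}
\sigma(m,q,r)=4\sideset{}{'}\sum_{i=0}^{mr}\saw{\frac{iq}n}
=-\frac2n\sum_{k=1}^{n-1}\cot\frac{\pi k}n\,\cot\frac{\pi qk}n\,\sin^2\frac{\pi qrk}m .
\end{equation}
The second follows from the finite Fourier expansion of $\saw{\cdot/n}$; see also \cite{CG}. We use \eqref{eq:Sum} to regard $\sigma$ as a function of $q$ modulo $n$ and $r$ modulo $m$. It vanishes at $r=0$, it is even in $r$, and
\begin{equation}\label{eq:Symmetries}
\sigma(m,-q,r)=-\sigma(m,q,r),\qquad \sigma(m,q^*,r)=\sigma(m,q,q^*r).
\end{equation}

\begin{definition}
We call $q$ {\it admissible} if $\sigma(m,q,r)=\pm1$ for all $0<r<m$, and {\it normalized} if in addition $\sigma(m,q,1)=1$.
\end{definition}

If $q$ is admissible, then so are $-q$ and $\pm q^*$. Exactly one of $\pm q$, and exactly one of $\pm q^*$, is normalized.

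\begin{prop}[Casson--Gordon \cite{CG}]\label{prop:CG}
Let $p>1$, and suppose that one of the following holds.
\begin{enumerate}
\item $Y=L(p,q)$ bounds a topological rational homology ball $W$, and $\pi_1(Y)\to\pi_1(W)$ is onto.
\item $K(p,q)$ is a topologically slice knot, and $p$ is a prime power.
\end{enumerate}
Then $p=m^2$ for some $m$, and $q$ is admissible.
\end{prop}

These are \cite[Theorems~1--3]{CG}. They are stated there in the smooth category. As is well known, the proofs hold topologically, because locally flat surfaces have normal bundles \cite{FQ} and the $G$-signature theorem is valid in this setting \cite[\S14B]{Wall}; see \cite{Miller} for this use of~(2). Since \cite{CG} states (1) for ribbon knots, we recall why it needs only the stated hypothesis. The kernel of $H_1(Y)\to H_1(W)$ has order $m$, where $p=m^2$. Hence every nontrivial character $\chi$ of $H_1(Y)$ of order dividing $m$ extends over $W$. Up to an overall sign, the numbers $\sigma(m,q,r)$ are the signatures of $W$ twisted by these characters. The twisted homology $H_*(Y;\chi)$ vanishes, so $H_1(W;\chi)=0$ by surjectivity, and $H_3(W;\chi)=0$ by duality. As $W$ has Euler characteristic $1$, the space $H_2(W;\chi)$ is one-dimensional. Thus the odd integer $\sigma(m,q,r)$ is $\pm1$.

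\subsection{From signatures to lattice points}
From now on $q$ is normalized. Put
\[
d=[q]_m,\qquad \sigma(r)=\sigma(m,q,r),\qquad Y_x=[qx]_n .
\]
In particular $Y_0=0$ and $Y_m=dm$. The numbers $Y_0,\dots,Y_{m-1}$ are distinct modulo $m$. For $0\le j\le m$, let
\[
C(j)=\#\{0\le x<m \mid Y_x<jm\}.
\]

\begin{definition}\label{defn:eps}
For $k\in\Z$, let $t\in\{0,\dots,d-1\}$ be determined by $tm\equiv k\pmod d$. The {\it sign} $\eps(k)$ is $0$ if $t=0$, and $(-1)^{t-1}$ otherwise.
\end{definition}

\begin{lemma}\label{lem:Count}
We have $\sigma(r)=(-1)^{\lfloor rd/m\rfloor}$ for $0<r<m$. Moreover, $C(j)=j+1$ if $0<j<d$ and $\eps(j)=-1$, and $C(j)=j$ for all other $0\le j\le m$.
\end{lemma}
\begin{proof}
The cases $j=0,m$ are trivial. Given $0<j<m$, write $j=tm-rd$ with $0<r<m$, so that $t=\lfloor rd/m\rfloor+1$. By \eqref{eq:Sum},
\[
\frac{\sigma(r+1)-\sigma(r)}4=\sideset{}{'}\sum_{x=0}^m\saw{\frac{Y_x}n-\frac jm}.
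\]
The summand equals $\frac{Y_x}n-\frac12-\frac jm$, plus $1$ if $Y_x<jm$, plus $\frac12$ if $Y_x=jm$. The normalization $\sigma(1)=1$ says that $\sum'(\frac{Y_x}n-\frac12)=0$. Therefore
\[
C(j)-j=\frac{\sigma(r+1)-\sigma(r)}4+
\begin{cases}
1/2,& j<d,\\
1/4,& j=d,\\
0,& j>d.
\end{cases}
\]
If $j=d$, then $r=m-1$, $\sigma(r)=1$ and $\sigma(r+1)=0$, so $C(d)=d$. Otherwise both $\sigma(r)$ and $\sigma(r+1)$ are $\pm1$, and we use that the left side is an integer. For $j>d$ we get $\sigma(r+1)=\sigma(r)$ and $C(j)=j$. For $j<d$ we get $\sigma(r+1)=-\sigma(r)$ and $C(j)=j+\frac12(1-\sigma(r))$.

Now $\lfloor (r+1)d/m\rfloor-\lfloor rd/m\rfloor$ is $1$ if $j<d$ and $0$ if $j>d$. This gives the formula for $\sigma(r)$. Finally, if $j<d$, then $0<t<d$ and $tm\equiv j\pmod d$, so $\sigma(r)=(-1)^{t-1}=\eps(j)$.
\end{proof}

\begin{definition}
List the set $\{Y_0,\dots,Y_{m-1}\}+n\Z$ in increasing order as $(h_k)_{k\in\Z}$, with $h_0=0$. The {\it deviations} are the integers $\delta_k=h_k-km$.
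\end{definition}

The deviations have period $m$, and $\delta_0=0,\delta_1,\dots,\delta_{m-1}$ are distinct modulo $m$. For $0<k<m$, we have $\delta_k>0$ if and only if $C(k)\le k$, and $\delta_k<m$ if and only if $C(k+1)\ge k+1$. So Lemma~\ref{lem:Count} gives
\begin{equation}\label{eq:Deviation}
\delta_k<m\ \text{ for all }k,\qquad
\sgn\delta_k=\begin{cases}\eps(k),&0\le k<d,\\ 1,& d\le k<m.\end{cases}
\end{equation}

\begin{lemma}\label{lem:Conjugation}
There are integers $k_0$ and $c$ such that $c\equiv-d\pmod m$ and $\delta_{k_0-k}=c-\delta_k$ for all $k$.
\end{lemma}
\begin{proof}
Since $Y_{m-1-x}\equiv(m-1)q-Y_x\pmod n$, the reflection $h\mapsto(m-1)q-h$ preserves the set of the $h_k$. It reverses order, so $h_{k_0-k}=(m-1)q-h_k$ for some $k_0$. Take $c=(m-1)q-k_0m$.
\end{proof}

\begin{rmk}\label{rmk:Correction}
Here is the link with correction terms; it is not used in the proofs. Let $D(i)$, $i\in\Z/n$, be the correction terms of $L(n,q)$. The recursion in \cite[Proposition~4.8]{OSz} gives $D(i+q)-D(i)=(2[i]_n+1-n)/n$, for a suitable orientation. Summing $m$ such differences, we find that
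\[
D(qm-h_k)-D(-h_k)=\mathrm{constant}-2\delta_k/m .
\]
Lemma~\ref{lem:Conjugation} thus expresses the conjugation symmetry of $D$. If $L(n,q)$ bounds a smooth rational homology ball, then $D$ vanishes on a coset of $m\Z$. The same summation then shows that the deviations are $m$ consecutive integers. This is the counterpart of the changemaker condition of \cite{Greene,BHMNOV}.
\end{rmk}

We first dispose of the extreme values of $d$.

\begin{prop}\label{prop:Type1}
If $d=1$ or $d=m-1$, then $q$ is of Type {\bf 1}.
\end{prop}
\begin{proof}
Write $q=km\pm1$, and let $g=\gcd(k,m)$. If $q=km+1$, then $Y_x=m[kx]_m+x$ for $0\le x<m$, so $g=C(1)\le2$. If $q=km-1$, then $Y_x=m[kx-1]_m+(m-x)$ for $0<x<m$, and $[kx-1]_m\ge g-1$. So $g\ge3$ would give $C(2)=1$, contrary to Lemma~\ref{lem:Count}.
\end{proof}

\section{Lattice points in a rectangle}\label{sec:Rectangle}

In Sections~\ref{sec:Rectangle}--\ref{sec:q} we assume that $1<d<m-1$. We also assume that $q$ is {\it minimal}, which means that $[q]_m\le[q^\dagger]_m$, where $q^\dagger$ is the normalized one of $\pm q^*$. Write
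\[
m=fd+s,\qquad f\ge1,\quad 0<s<d.
\]
Consider the lattice
\[
\Gamma=\{(x,y)\in\Z^2\mid y\equiv qx\pmod n\}.
\]
Let $H=dm$, let $w=(m,H)\in\Gamma$, and let $R$ be the set of points of $\Gamma$ in the rectangle $[0,m]\times[0,H]$. Distinct points of $R$ differ in both coordinates, and $R$ is preserved by $P\mapsto w-P$.

\subsection{The vertical order}
Since $C(d)=d$, the set $R$ has $d+1$ points. From bottom to top, they are
\[
P_k=(x_k,\ km+z_k),\qquad 0\le k\le d,
\]
where $P_0=0$, $P_d=w$, $z_k=\delta_k$ for $k<d$, and $z_d=0$. The last assertion of the next lemma is loosely analogous to the changemaker condition.

\begin{lemma}\label{lem:Bound}
The integer $d$ is odd, and $c>0$. For $0\le k\le d$,
\[
z_{d-k}=-z_k,\qquad \sgn z_k=\eps(k),\qquad |z_k|<d .
\]
\end{lemma}
\begin{proof}
We have $P_{d-k}=w-P_k$, so $z_{d-k}=-z_k$. The signs are given by \eqref{eq:Deviation}. In particular $z_k\ne0$ for $0<k<d$, so $d$ is odd. It also follows that $\delta_0+\dots+\delta_{d-1}=0$, while $\delta_d,\dots,\delta_{m-1}$ are positive. By Lemma~\ref{lem:Conjugation}, $mc=2(\delta_0+\dots+\delta_{m-1})>0$. Since $c\equiv-d\pmod m$, we get $c\ge m-d$. Hence
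\[
\delta_k=c-\delta_{k_0-k}>c-m\ge-d
\]
for all $k$. Apply this to both $k$ and $d-k$.
\end{proof}

\subsection{The horizontal order}
Let $j_k\in\{0,\dots,d\}$ be the number of points of $R$ to the left of $P_k$.

\begin{lemma}\label{lem:Rank}
For $0\le k\le d$, we have $z_k=dx_k-mj_k$.
\end{lemma}
\begin{proof}
Since $z_k\equiv dx_k\pmod m$, the number $i_k=(dx_k-z_k)/m$ is an integer. We have $i_0=0$ and $i_d=d$, so it suffices to show that $x_k<x_l$ implies $i_k<i_l$. By Lemma~\ref{lem:Bound},
\[
m(i_l-i_k)=d(x_l-x_k)-(z_l-z_k)>d-2d>-m ,
\]
so $i_l\ge i_k$. If equality holds, then $z_l-z_k=d$, and hence $z_k<0<z_l$. Now $-z_l=z_{d-l}$ is a deviation, so $c+z_l$ is one as well, by Lemma~\ref{lem:Conjugation}. It is positive, and it is congruent modulo $m$ to the negative deviation $z_k$. This is impossible.
\end{proof}

The {\it successor} of $P\in R\setminus\{w\}$ is the next point $P'\in R$ to its right, and $P'-P$ is a {\it step}. By Lemma~\ref{lem:Rank},
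\begin{equation}\label{eq:Step}
\text{a step with first coordinate $g$ changes $z$ by $dg-m$.}
\end{equation}
Let $u=(a,\beta)$ be the successor of $0$. Let $v=(b,-\gamma)\in\Gamma$ have $b>0$ as small as possible, subject to $0<\gamma<H$. Thus, for $(x,y)\in\Gamma$ with $x>0$,
\begin{equation}\label{eq:Minimal}
0<y\le H\ \Longrightarrow\ x\ge a,\qquad\quad -H<y<0\ \Longrightarrow\ x\ge b,
\end{equation}
with equality only for $u$ and $v$, respectively. The next lemma is the classical three gap theorem (see \cite{Slater}). We include a proof, as the behavior at the boundary of the rectangle matters.

\begin{lemma}\label{lem:ThreeGap}
The step from $P=(x,y)\in R\setminus\{w\}$ is $u$ if $y\le H-\beta$, it is $v$ if $y>\gamma$, and it is $u+v$ otherwise.
\end{lemma}
\begin{proof}
Let $P'=P+(g,h)$ be the successor. Then $P'$ has positive height, and $0<|h|<H$ since $d\ge3$.

Suppose $y\le H-\beta$. Applying \eqref{eq:Minimal} to $w-P$ gives $P+u\in R$. If $g<a$, then $h<0$, and $P+u-P'$ violates \eqref{eq:Minimal}. So $P'=P+u$.

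Suppose $y>\gamma$. Then $P+v\in R$, as otherwise $P+v-w$ violates \eqref{eq:Minimal}. If $g<b$, then $h>0$, and $P+v-P'$ violates \eqref{eq:Minimal}. So $P'=P+v$.

In the remaining case, $-\gamma<h<\beta$. If $h>0$, apply \eqref{eq:Minimal} to $(g,h)$ and then to $(g,h)-u$. If $h<0$, apply it to $(g,h)$ and then to $(g,h)-v$. Either way $g\ge a+b$. Since $P+u+v$ has height between $0$ and $H$, it equals $P'$.
\end{proof}

Let $L+1$, $M$ and $N$ be the numbers of steps equal to $u$, $u+v$ and $v$, respectively, and put $K=M+N+1=d-L$. By Lemma~\ref{lem:ThreeGap}, the step from $P_k$ is $u$ for $k\le L$, it is $u+v$ for $L<k\le L+M$, and it is $v$ for $L+M<k<d$. The step into $P_k$ equals the step from $P_{d-k}$. So the steps $v$, $u+v$ and $u$ end at the points with indices in $[1,N]$, $[N+1,N+M]$ and $[K,d]$, respectively. In particular $P_K=u$, and $L\ge1$ because $u\ne w$. Adding the first coordinates of all the steps gives
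\begin{equation}\label{eq:m}
m=ad+bM+(b-a)N .
\end{equation}

\begin{lemma}\label{lem:Relations}
The following relations hold:
\begin{align}
z_{k+K}-z_k&=ad-m, && 0\le k\le L,\tag{U}\label{eq:U}\\
z_k+z_{N+1-k}&=bd-m, && 1\le k\le N,\tag{V}\label{eq:V}\\
z_k+z_{2N+M+1-k}&=(a+b)d-m, && N<k\le N+M.\tag{W}\label{eq:W}
\end{align}
In particular, $z_K=-z_L=ad-m$.
\end{lemma}
\begin{proof}
Translations preserve the vertical order. Hence, in the three given ranges,
\[
P_{k+K}=P_k+u,\qquad P_k=P_{k+L+M}+v,\qquad P_k=P_{k-N+L}+u+v .
\]
Now use \eqref{eq:Step} and $z_{d-k}=-z_k$.
\end{proof}

\subsection{The sequence of signs}
We call an integer $k$ {\it positive} or {\it negative} according to the sign $\eps(k)$; for $0<k<d$ this is the sign of $z_k$. A {\it run} of a sequence is a maximal interval of indices on which it is constant. Since $d$ is odd, Definition~\ref{defn:eps} gives
\begin{equation}\label{eq:Anti}
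\eps(-k)=-\eps(k),\qquad \eps(s)=1,\qquad \eps(k+s)=-\eps(k),
\end{equation}
where the last equality holds unless $d$ divides $k$ or $k+s$. Here $s$ may be replaced by $m$, as $\eps$ has period $d$. In particular,
\begin{equation}\label{eq:Palindrome}
\eps(s-k)=\eps(k)\qquad\text{for }0<k<s .
\end{equation}
Let $\kappa$ be the even integer with $|\kappa|<d$ and $\kappa m\equiv-1\pmod d$, and let $\rho=\lfloor d/|\kappa|\rfloor$.

\begin{lemma}\label{lem:Runs}
For $0<k<d$ we have $\eps(k)=(-1)^{\lfloor\kappa k/d\rfloor}$. Consequently $\eps(1)=\sgn\kappa$, and the sequence $\eps(1),\dots,\eps(d-1)$ has $|\kappa|$ runs, the $i$-th of which consists of the integers between $(i-1)d/|\kappa|$ and $id/|\kappa|$. The first run has length $\rho$, and every run has length $\rho$ or $\rho+1$.
\end{lemma}
\begin{proof}
The integer $t$ of Definition~\ref{defn:eps} is $d-[\kappa k]_d$. Since $\kappa$ is even and $d$ is odd, $[\kappa k]_d\equiv\lfloor\kappa k/d\rfloor\pmod 2$.
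\end{proof}

Minimality of $q$ is used only through the next lemma.

\begin{lemma}\label{lem:ShortRuns}
We have $|\kappa|m\ge d^2-1$. If $f\le2$, then $\rho\le f$.
\end{lemma}
\begin{proof}
Let $r=[q^*]_m$, and write $rd=1+\kappa_0m$, with $0<\kappa_0<d$. By \eqref{eq:Symmetries} and Lemma~\ref{lem:Count}, $\sigma(m,q^*,1)=\sigma(r)=(-1)^{\kappa_0}$. If $\kappa_0$ is even, then $\kappa=\kappa_0$ and $[q^\dagger]_m=r$. If $\kappa_0$ is odd, then $\kappa=\kappa_0-d$ and $[q^\dagger]_m=m-r$. In both cases $[q^\dagger]_m=|1+\kappa m|/d$, and this is at least $d$.

If $f\le 2$, then $d\ge f+1$, so
\[
\frac d{|\kappa|}\le\frac{dm}{d^2-1}\le\frac{(f+1)d^2-d}{d^2-1}\le f+1 .
\]
The left side is not an integer, so $\rho\le f$.
\end{proof}

\section{Three different steps}\label{sec:Three}

The goal of this section is the following proposition.

\begin{prop}\label{prop:Three}
Either $M=0$ or $N=0$.
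\end{prop}

Assume throughout the section that $M,N\ge1$. Then $d=L+M+N+1\ge5$, as $d$ is odd.

\begin{lemma}\label{lem:Cases}
The triple $(f;a,b)$ is one of
\[
(3;3,2),\quad(2;3,1),\quad(2;2,1),\quad(1;1,2),\quad(1;2,1),\quad(1;1,1).
\]
\end{lemma}
\begin{proof}
Since $|z_k|<d$, Lemma~\ref{lem:Relations} gives $|ad-m|<d$, $|bd-m|<2d$ and $|(a+b)d-m|<2d$. So $a\in\{f,f+1\}$, $b\ge f-1$ and $a+b\le f+2$. Apart from the listed triples, this allows only $(2;2,2)$. But $a=b$ implies that $n$ divides $\beta+\gamma$, whereas $0<\beta+\gamma<2dm<n$ when $f=2$.
\end{proof}

We will repeatedly use two observations. If $z_k+z_l>0$, then $k$ and $l$ are not both negative. If $z_k+z_l>d$, then both are positive, by Lemma~\ref{lem:Bound}. The same holds with the signs reversed.

\subsection{$f\ge2$}
Here $bd-m<-d$. By \eqref{eq:V}, the indices $1,\dots,N$ are negative.

\begin{lemma}
The cases $(3;3,2)$ and $(2;3,1)$ do not occur.
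\end{lemma}
\begin{proof}
In both cases $(a+b)d-m>d$, so $N+1,\dots,N+M$ are positive by \eqref{eq:W}. Thus $\rho=N$, and the second run has length $N$ or $N+1$.

In the case $(3;3,2)$, equation \eqref{eq:m} gives $s=2M-N$. Also $z_K=-s<0$, so the second run has length exactly $M$. If $M=N$, then $s=N$ is negative. If $M=N+1$, then $N$ and $N+s=K$ are both negative. Each possibility contradicts \eqref{eq:Anti}.

In the case $(2;3,1)$, we have $z_K=3d-m>0$, so the second run has length at least $M+1$, and $M\le N$. By \eqref{eq:m}, $2N-M\equiv-m\pmod d$, so $2N-M$ is negative. Since $N+1,\dots,2N$ are positive, this forces $M=N$. But then $K=2N+1$ and $K+m\equiv N+1$ are both positive, contradicting \eqref{eq:Anti}.
\end{proof}

\begin{lemma}
The case $(2;2,1)$ does not occur.
\end{lemma}
\begin{proof}
By \eqref{eq:m}, $s=M-N$, so $K=s+2N+1$. By \eqref{eq:U}, $z_K=-s<0$ and $z_{K+1}=z_1-s<0$. Hence $2N+1$ and $2N+2$ are positive, by \eqref{eq:Anti}. If $\rho=N$, then one of these two indices begins the third run, which is negative. So $N<\rho$, and Lemma~\ref{lem:ShortRuns} gives $N=1$ and $\rho=2$. Thus $1,2$ are negative, $3,4$ are positive, and $s\ge3$.

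Relation \eqref{eq:W} now reads $z_k+z_{s+4-k}=d-s>0$ for $2\le k\le s+2$. If $s\ge4$, then $s-1$ and $s-2$ lie in this range, and they are negative by \eqref{eq:Palindrome}. So $5$ and $6$ are positive, giving a run of length at least $4>\rho+1$.

If $s=3$, then $d\ge K+1=7$. Since $\kappa<0$, we have $3|\kappa|\equiv1\pmod d$, and $|\kappa|<d/2$, so $3|\kappa|=d+1$. Lemma~\ref{lem:ShortRuns} gives $2d+3=m\ge3(d-1)$, that is, $d\le6$. This is a contradiction.
\end{proof}

\subsection{$f=1$, $a+b=3$}
When $f=1$, Lemma~\ref{lem:ShortRuns} gives $\rho=1$. So
\begin{equation}\label{eq:Two}
\eps(2)=-\eps(1),\quad\text{and every run has length at most $2$.}
\end{equation}

\begin{lemma}
The cases $(1;1,2)$ and $(1;2,1)$ do not occur.
\end{lemma}
\begin{proof}
Since $3d-m>d$, the indices $N+1,\dots,N+M$ are positive by \eqref{eq:W}. In particular $M\le2$.

In the case $(1;1,2)$, we have $s=2M+N$, so $K=s-M+1$. As $z_K=-s<0$, we get $K\ne s$. Hence $M=2$, and $\eps(1)=\eps(s-1)=\eps(K)=-1$. By \eqref{eq:V}, $z_1+z_N=2d-m>0$, so $N$ is positive. Then $N,N+1,N+2$ contradict \eqref{eq:Two}.

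In the case $(1;2,1)$, we have $z_K=2d-m>0$, so $M=1$ and $K=N+2$. By \eqref{eq:m}, $N+1+m\equiv2\pmod d$. Hence $\eps(2)=-1$ and $\eps(1)=1$. By \eqref{eq:U}, $z_{K+1}=z_1+2d-m>0$. Then $N+1,N+2,N+3$ contradict \eqref{eq:Two}.
\end{proof}

\subsection{$f=1$, $a=b=1$}
Here $s=M$ by \eqref{eq:m}. Put $J=N+1\ge2$ and $e=d-s$, so that
\[
K=J+s,\qquad L+J=e .
\]
We have $s\ge3$. Indeed, $s\ne1$ because $d<m-1$. If $s=2$, then $2\kappa\equiv-1\pmod d$, so $|\kappa|\le(d+1)/2$; Lemma~\ref{lem:ShortRuns} then gives $d+2\ge2(d-1)$, contrary to $d\ge5$.

By Lemma~\ref{lem:Relations} and \eqref{eq:Anti}, the signs obey the following rules.
\begin{enumerate}
\item[(a)] $J$ and $L$ are positive.
\item[(b)] If $0<k<L$ and $k$ is negative, then $J+k$ is positive.
\item[(c)] If $0<k<J$ and $k$ is positive, then $J-k$ is negative.
\item[(d)] If $J\le k<J+s$ and $k$ is negative, then $2J+s-1-k$ is positive.
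\item[(e)] $e$ is negative, and $\eps(e+k)=-\eps(k)$ for $0<k<s$.
\end{enumerate}
Rule (a) holds since $z_K=-z_L=-s$. Rules (b), (c) and (d) come from \eqref{eq:U}, \eqref{eq:V} and \eqref{eq:W}, whose right sides are $-s$, $-s$ and $e$.

\begin{lemma}
We have $\eps(1)=1$.
\end{lemma}
\begin{proof}
Suppose that $1$ is negative, so that $2$ is positive. Then $L>1$, and $J,J+1$ are positive by (a) and (b). By \eqref{eq:Two}, $J-1$ is negative.

If $J>2$, then $J-2$ is negative by (c). So the four indices $J-2,\dots,J+1$ lie in two consecutive runs, and $2d/|\kappa|>3$ by Lemma~\ref{lem:Runs}. Hence $3$ lies in the second run, and is positive. As $J-1$ is negative, $J>3$. So $J-3$ is negative by (c), contradicting \eqref{eq:Two}.

If $J=2$, then $2,3$ are positive, and $4$ is negative. By (d), $s-1$ is positive. This contradicts \eqref{eq:Palindrome}.
\end{proof}

\begin{lemma}
We have $J\ge3$ and $L\ge3$.
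\end{lemma}
\begin{proof}
Since $2$ is negative, (a) shows that we only need to exclude $L=1$. In that case $J=e-1$. By (e), $e$ and $e+1$ are negative. By (d), $d-3$ and $d-4$ are positive. So $2,3,4$ are all negative, contradicting \eqref{eq:Two}.
\end{proof}

\begin{lemma}
The case $(1;1,1)$ does not occur.
\end{lemma}
\begin{proof}
We have $d/2<\kappa<d$. Also $\kappa\ne d-1$, because $s\ne1$. So $3\le d-\kappa<d/2$. For $0<k<d$, let
\[
\eta(k)=(-1)^{k+1}\eps(k)=(-1)^{\lfloor(d-\kappa)k/d\rfloor},
\qquad\text{and let}\qquad \ell=\Big\lfloor\frac d{d-\kappa}\Big\rfloor\ge2 .
\]
The first run of $\eta$ is $[1,\ell]$, every run of $\eta$ has length $\ell$ or $\ell+1$, and $d>3\ell$. In $[1,\ell]$, the odd indices are positive and the even ones are negative.

Let $k_1$ be the largest odd integer that is at most $\min(\ell,J-1)$, and let $k_2$ be the largest even integer that is at most $\min(\ell,L-1)$. Then $k_1\ge1$ and $k_2\ge2$. By (a), (b) and (c), $\eta$ takes the same value at
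\[
J-k_1,\ \dots,\ J-3,\ J-1,\ J,\ J+2,\ \dots,\ J+k_2 .
\]
No run of $\eta$ has length one, so these indices lie in a single run.

If $J>\ell$, then $k_1\ge\ell-1$, and this run has length at least $\ell+2$, which is impossible. So $J\le\ell$, the run is the first one, and $J+k_2\le\ell$. Then $k_2\le\ell-3$, which forces $L<\ell$. By (a), both $J$ and $L$ are odd. Therefore $e$ is even, $k_2=L-1$, and $e-1\le\ell$. By (e), $e$ and $e+1$ are negative, so $\eta(e)=1$ and $\eta(e+1)=-1$. We conclude that $\ell=e$, and hence $s=d-e>2e$.

By \eqref{eq:Palindrome}, $s-e$ and $s-e-1$ are negative, and both lie in the range of (d). So $2J-1+e$ and $2J+e$ are positive. By (e), $2J-1$ and $2J$ are negative, so $\eta(2J-1)\ne\eta(2J)$. But $2J\le2e$, and $\eta$ is constant on each of $[1,e]$ and $[e+1,2e]$. Thus $2J-1=e$, which is absurd since $e$ is even.
\end{proof}

We have excluded all the triples in Lemma~\ref{lem:Cases}, so Proposition~\ref{prop:Three} is proved.

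\section{Determining $q$}\label{sec:q}

By Proposition~\ref{prop:Three}, at most one step other than $u$ occurs. One does occur, since otherwise $m=ad$. Call it $u'$, and write its first coordinate as $a-\lambda$, where $\lambda\in\Z$.

\begin{lemma}\label{lem:Linear}
For $0\le k\le d$, we have $k\equiv Kj_k\pmod d$ and $z_k=\lambda(k-j_k)$. Moreover,
\begin{equation}\label{eq:Lambda}
\lambda(K-1)\equiv-m\pmod d,\qquad 0<|\lambda|(K-1)<d .
\end{equation}
\end{lemma}
\begin{proof}
The step $u'$ occurs $K-1$ times, so $m=ad-\lambda(K-1)$. The step $u$ changes $k$ by $K$. The step $u'$ carries the indices $[L+1,d-1]$ to $[1,K-1]$, so it changes $k$ by $K-d$. Both change $j_k$ by $1$. By \eqref{eq:Step}, they change $z_k$ by $\lambda(K-1)$ and $\lambda(K-d-1)$, respectively. The first two claims follow by induction along the steps. Finally, $\lambda(K-1)=ad-m=z_K$, and $0<|z_K|<d$.
\end{proof}

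Let $\nu=\sgn\lambda$, and let $G=\{0<k<d\mid j_k<k\}$. By Lemma~\ref{lem:Linear}, $G$ is the set of indices of sign $\nu$. Clearly $1\notin G$. So $\sgn\kappa=-\nu$, and $G$ is the union of the even-numbered runs of $\eps$.

\begin{lemma}\label{lem:Kappa}
Either $|\kappa|=2$, or $|\kappa|=d-1$ and $K=2$.
\end{lemma}
\begin{proof}
Suppose that $k,l\in G$ and $k+l<d$. Then $j_k+j_l<k+l<d$, and $j_{k+l}\equiv j_k+j_l\pmod d$. Hence $k+l\in G$.

Assume $|\kappa|\ge4$. The second run begins at $\rho+1$, and $2d/|\kappa|<2\rho+2<d$. So $2\rho+2$ belongs to $G$ and lies beyond the second run, hence beyond the third. This gives $2\rho+2>3d/|\kappa|>3\rho$, so $\rho=1$. Therefore $2\in G$, which means that $j_2=1$, that is, $K=2$. Furthermore, $G$ contains all the even indices. Since $\eps(d-k)=-\eps(k)$, it contains no odd index. So there are $d-1$ runs, and $|\kappa|=d-1$.
\end{proof}

\begin{prop}\label{prop:Type23}
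We have $\lambda=\pm1$ and $\lambda q\equiv d(m+\lambda)\pmod n$. Moreover, $d$ divides $2m-\lambda$ or $m+\lambda$. Thus $\lambda q$ is of Type {\bf 2} or {\bf 3}.
\end{prop}
\begin{proof}
Suppose first that $|\kappa|=d-1$ and $K=2$. Then $\kappa\equiv\nu\pmod d$, so $m\equiv-\nu\pmod d$. By \eqref{eq:Lambda}, $\lambda\equiv\nu\pmod d$ and $|\lambda|<d$. Hence $\lambda=\nu$, and $d$ divides $m+\lambda$.

Suppose next that $|\kappa|=2$. Then $\kappa=-2\nu$, so $2m\equiv\nu\pmod d$, and \eqref{eq:Lambda} gives
\[
2|\lambda|(K-1)\equiv-1\pmod d .
\]
Since $j_K=1<K$, the index $K$ lies in $G$, which is the second half of $[1,d-1]$. So $K-1\ge(d-1)/2$. If $|\lambda|\ge2$, then \eqref{eq:Lambda} forces $|\lambda|(K-1)=d-1$, and the congruence fails. Hence $\lambda=\nu$, and $d$ divides $2m-\lambda$.

It remains to find $q$. Write $q=d+q_1m$. By Lemma~\ref{lem:Rank}, the height of $P_k$ is $dx_k+m(k-j_k)$. As $P_k\in\Gamma$, we get $k-j_k\equiv q_1x_k\pmod m$. Therefore
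\[
dx_k\equiv z_k=\lambda(k-j_k)\equiv\lambda q_1x_k\pmod m
\]
for all $k$. Both $a$ and $a-\lambda=a\mp1$ are differences of two of the $x_k$, so $q_1\equiv\lambda d\pmod m$. Thus $q\equiv d+\lambda dm\pmod n$.
\end{proof}

\begin{ex}
Take $m=5$, and consider $q=18$ and $q=8$. Both have $\sigma(1)=1$ and $d=3$, so $(\eps(1),\eps(2))=(-1,1)$. For $q=18$, the deviations are $0,-1,1,3,2$. They have no gaps, and $18=3(5+1)$ appears in Table~\ref{table:Types}. For $q=8$, the deviations are $0,2,-2,1,4$. They satisfy the bound of Lemma~\ref{lem:Bound}, but their signs are wrong, and indeed $\sigma(5,8,2)=3$.
\end{ex}

\section{Proofs of the main results}\label{sec:Proofs}

We quote the following facts from the smooth category.

\begin{theorem}[Lisca \cite{Lisca}; see also \cite{CG,BBL}]\label{thm:Lisca}
Let $p>1$. The lens space $L(p,q)$ bounds a smooth rational homology ball if and only if $p=m^2$ and one of $\pm q,\pm q^*$ is congruent modulo $m^2$ to an entry of Table~\ref{table:Types}. In this case it bounds such a ball having only handles of index at most two, and if $p$ is odd, then $K(p,q)$ is a ribbon knot.
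\end{theorem}

If a connected $4$--manifold has only handles of index at most two, then the fundamental group of its boundary maps onto its own.

\begin{proof}[Proof of Theorem~\ref{thm:Classification}]
Suppose that $q$ is admissible. After replacing $q$ by one of $\pm q,\pm q^*$, we may assume that it is normalized and minimal. If $[q]_m$ is $1$ or $m-1$, apply Proposition~\ref{prop:Type1}. Otherwise apply Proposition~\ref{prop:Type23}. In both cases $q$ or $-q$ appears in Table~\ref{table:Types}.

Conversely, suppose that one of $\pm q,\pm q^*$ appears in the table. By Theorem~\ref{thm:Lisca}, the hypothesis of Proposition~\ref{prop:CG}~(1) holds, so $q$ is admissible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Top}]
(1) If $Y=L(p,q)$ bounds such a topological ball, then $p=m^2$ and $q$ is admissible, by Proposition~\ref{prop:CG}~(1). By Theorems~\ref{thm:Classification} and~\ref{thm:Lisca}, $Y$ bounds a smooth rational homology ball. The converse follows from Theorem~\ref{thm:Lisca}.

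(2) Ribbon knots are homotopy-ribbon. Conversely, let $D$ be a topological homotopy-ribbon disk for $K(p,q)$. The double cover of $B^4$ branched along $D$ is a topological rational homology ball with boundary $L(p,q)$, and the fundamental group of the boundary maps onto that of the ball. So $p=m^2$ and $q$ is admissible. By Theorems~\ref{thm:Classification} and~\ref{thm:Lisca}, $K(p,q)$ is ribbon.

(3) Argue as in (2), using Proposition~\ref{prop:CG}~(2).
\end{proof}

\end{document}
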